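# Ground states of large bosonic systems in a magnetic field: condensation and phonons in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Bose–Hubbard gas in dimension $d\ge2$, at large filling, in a periodic magnetic field. The field is a staggered flux of any value other than $\pi$, plus an arbitrary weak inversion-symmetric perturbation. We prove that the ground state condenses in the Gross–Pitaevskii minimizer, with a depletion that stays small as the volume tends to infinity at fixed density and coupling. In the same limit the low-lying spectrum converges to that of free phonons. The proof uses no positivity of the ground state. It combines an exact representation in terms of currents with a convergent renormalization group for complex weights.

## 1. Introduction

Condensation in the Gross–Pitaevskii limit is well understood [LS1], also when a magnetic field is present [LS2, NRS]. In that limit the size of the system is tied to the healing length, and the proofs rely on the resulting compactness. One would like to know whether the Gross–Pitaevskii minimizer still describes the condensate when the volume is sent to infinity first.

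The available proofs of condensation in the thermodynamic limit rest on positivity. A magnetic flux removes this tool, because the ground state and the weights of the path integral become complex. In this paper we prove condensation in the thermodynamic limit for a class of lattice gases with magnetic flux, and we determine their low-lying spectrum.

Let $d\ge2$, let $p$ be an even integer, and let $\Lambda=(\mathbb Z/\ell\mathbb Z)^d$, where $\ell/p$ is a power of two. We put $N=\lfloor\rho|\Lambda|\rfloor$ bosons in $\Lambda$, with Hamiltonian
$$H=\sum_{j=1}^Nh_j+\frac g\rho\sum_{j<k}\delta_{x_j,x_k},\qquad (hv)_x=\sum_{y\sim x}\big(v_x-e^{iA_{xy}}v_y\big)+V_xv_x .\tag{1.1}$$
The real potentials $A_{xy}=-A_{yx}$ and $V_x$ are $p\mathbb Z^d$-periodic and inversion symmetric:
$$A_{-x,-y}=A_{xy},\qquad V_{-x}=V_x.\tag{1.2}$$
Call a plaquette *black* if it is parallel to the first two axes and its base point has $x_1+x_2$ even. Let $A^\Phi=\Phi/4$ on the counterclockwise edges of black plaquettes, and $A^\Phi=0$ on edges in the other $d-2$ directions. This is the staggered field with flux $\pm\Phi$. We fix $|\Phi|<\pi$ and assume
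$$|A-A^\Phi|\le\varepsilon,\qquad |V|\le\varepsilon g,\qquad g\ge\varepsilon^{-1},\qquad \rho\ge\varepsilon^{-1}\sqrt g .\tag{1.3}$$
The Gross–Pitaevskii functional is
$$\mathcal E_{\rm GP}(v)=\langle v,hv\rangle+\frac g2\sum_x|v_x|^4,\qquad \|v\|^2=|\Lambda|.$$

**Theorem 1.1 (Condensation in the thermodynamic limit).**
*There are $\varepsilon,\sigma,C>0$, depending only on $d,p,\Phi$, such that the following holds under (1.2) and (1.3), for all $\ell\ge C$. Up to phases, $\mathcal E_{\rm GP}$ has a unique minimizer $u$ and $H$ has a unique ground state $\Psi$. Let $u_\Lambda=|\Lambda|^{-1/2}u$, and let $\gamma^{(k)}_\Psi$ be the reduced density matrices, normalized to trace one. Then*
$$\boxed{1-\langle u_\Lambda,\gamma^{(1)}_\Psi u_\Lambda\rangle\le C\Big(\frac{\sqrt g}{\rho}\Big)^{\sigma}+C\ell^{-\sigma}.}\tag{1.4}$$
*The first term on the right is less than $1/2$. In particular, for fixed $A,V,g$,*
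$$\boxed{\lim_{\rho\to\infty}\limsup_{\ell\to\infty}\operatorname{Tr}\Big|\gamma_\Psi^{(k)}-|u_\Lambda^{\otimes k}\rangle\langle u_\Lambda^{\otimes k}|\Big|=0,\qquad\forall k\in\mathbb N.}\tag{1.5}$$

**Theorem 1.2 (Phonon spectrum).**
*Under the same assumptions, keep $A,V,g,\rho$ fixed, and let $E_0\le E_1\le\dots$ be the eigenvalues of $H$. There is a positive definite matrix $\mathbf c$ such that*
$$\boxed{\lim_{\ell\to\infty}\ell\,(E_i-E_0)=\epsilon_i,\qquad\forall i\ge0,}\tag{1.6}$$
*where $\epsilon_0\le\epsilon_1\le\dots$ lists, with multiplicity, the finite sums*
$$\sum_{k\in2\pi\mathbb Z^d\setminus\{0\}}n_k\sqrt{k\cdot\mathbf ck},\qquad n_k\in\{0,1,2,\dots\}.$$
*As $\varepsilon\to0$, the matrix $\mathbf c/(2g)$ tends to $\operatorname{diag}(\cos\frac\Phi4,\cos\frac\Phi4,1,\dots,1)$.*

Condensation in the thermodynamic limit was first proved for hard-core lattice bosons at half filling, by reflection positivity [KLS, ALSSY]. It was recently obtained for dilute continuum gases without magnetic field [O1, O2]; the ground state argument of [O1] compares positive measures on Brownian paths. Energy methods reach boxes whose size is tied to the small parameter, see [J] and its references. The renormalization group has been applied order by order [Be, CG], and constructively up to the formation of the potential well [BFKT]. To our knowledge, Theorem 1.1 is the first proof of condensation at fixed density and coupling for a gas with short-range interactions and a flux that breaks time reversal.

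Bogoliubov's spectrum is known in the mean-field and Gross–Pitaevskii limits and somewhat beyond [S, DN, BBCS, BCS]. In those results the effective coupling tends to zero as the system grows. In Theorem 1.2 it is fixed, and $\mathbf c$ contains the quantum corrections to the speed of sound.

Our results are limited to lattice gases with large $g$, and they do not cover uniform rotation. The exponent $\sigma$ is not optimal. The value $\Phi=\pi$ has to be excluded, since the Gross–Pitaevskii minimizer is then not unique.

## 2. Overall strategy

We write $D=d+1$. Multiplying $p$ by a power of two, we may assume $p\ge100D$. Five parameters will be fixed in the following order: $r$ small, $\eta$ large, $L$ a large power of two, $\kappa$ small, $\varepsilon$ small.

**Notation.** Constants $c,C$ depend only on $d,p,\Phi,r,\eta$. Constants $C_L$ may also depend on $L$. Constants $c_0,C_0$ depend only on $d,p,\Phi$.

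**Step 1 (The condensate).** We begin with the classical problem.

**Lemma 2.1 (Gross–Pitaevskii minimizer).** *Up to a phase, the minimizer $u$ is unique. It is periodic and even, and $|u-1|\le C\varepsilon$. Put $t_{xy}=\bar u_xe^{iA_{xy}}u_y$. There is a periodic plaquette function $\varpi=\sin(\Phi/4)\mathbb 1_{\rm black}+O(\varepsilon)$ such that*
$$\sum_e(\operatorname{Im}t_e)f_e=\sum_P\varpi_P\sum_{e\in\partial P}f_e\tag{2.1}$$
*for every antisymmetric edge function $f$.*

*Proof.* We first solve $hu+g|u|^2u=\mu u$ among periodic functions. Multiply the equation by $\bar u$. The imaginary part says that $\operatorname{Im}t$ is divergence free. The real part, divided by $g|u|^2$, reads $|u|^2+V/g-\mu/g=O(1/g)$.

For $A=A^\Phi$ and $V/g=1/g=0$, this system is solved by $u=1$. Once the means of $|u|^2$ and $\arg u$ are fixed, its linearization is triangular and invertible. The implicit function theorem gives a locally unique solution, which is even by (1.2). The current $\operatorname{Im}t$ then has mean zero. It is therefore a boundary on the period torus, which gives (2.1).

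For any $v$ on $\Lambda$,
$$\langle uv,(h+g|u|^2-\mu)uv\rangle=\sum_{e=(x,y)}\Big(\operatorname{Re}t_e\,|v_y-v_x|^2+2\operatorname{Im}t_e\operatorname{Im}(\bar v_xv_y)\Big).\tag{2.2}$$
For $\varepsilon=0$, the terms belonging to one black plaquette form a quadratic form with eigenvalues $2\cos\frac\Phi4-2\cos(k+\frac\Phi4)$, $k\in\{0,\pm\frac\pi2,\pi\}$. These are positive for $k\ne0$. The circulation of $\operatorname{Im}(\bar v_xv_y)$ around any plaquette is unchanged when a constant is added to $v$, so it is bounded by $C\sum|\nabla v|^2$ on that plaquette. By (2.1), the form (2.2) is thus at least $c\|\nabla v\|^2$. The claim follows from
$$\mathcal E_{\rm GP}(f)-\mathcal E_{\rm GP}(u)=\langle f,(h+g|u|^2-\mu)f\rangle+\tfrac g2\big\||f|^2-|u|^2\big\|^2.\qquad\square$$

**Step 2 (Phase representation).** As in the two-mode model of [ADS], we let the bosonic operators act on functions of angles $\theta_x$:
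$$a_x^\dagger=\bar u_xe^{i\theta_x},\qquad a_x=\bar u_x^{-1}e^{-i\theta_x}n_x,\qquad n_x=-i\partial_{\theta_x}.$$
The $N$-particle space is the span of the functions $e_n=e^{in\cdot\theta}$ with $n_x\ge0$ and $\sum n_x=N$. This identification is not unitary, but it preserves traces. Set
$$\delta=\sqrt{r/(2g)},\quad s^2=\delta g/\rho,\quad\rho_x=\rho|u_x|^2,\quad\vartheta=\theta/s,\quad\nu_x=s(n_x-\rho_x).$$
As $\varepsilon\to0$ we have $\delta\to0$, $s\to0$ and $s^2\rho\to\infty$. By the equation for $u$ and (2.1), $\delta H$ equals a real constant plus
$$\mathsf H=\sum_x\Big(\tfrac12\nu_x^2+b_x(\nabla\vartheta)\nu_x+U_x(\nabla\vartheta)\Big),\qquad b_x(\varphi)=\frac{\delta}{s|u_x|^2}\sum_{y\sim x}t_{yx}\big(1-e^{is\varphi_{xy}}\big),\tag{2.3}$$
where $(\nabla\vartheta)_{xy}=\vartheta_y-\vartheta_x$ and
$$\begin{aligned}U_x(\varphi)=\frac r{s^2}\Big[&\sum_{e\in\mathcal B(x)}\operatorname{Re}t_e(1-\cos s\varphi_e)-\sum_{P}\varpi_P\Big(\sum_{e\in\partial P}\sin s\varphi_e-\sin s\varphi_P\Big)\\&+C_\Phi\sum_{P\text{ black}}(1-\cos s\varphi_P)^2\Big].\end{aligned}$$
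Here $P$ runs over the plaquettes based at $x$, and $\varphi_P=\sum_{e\in\partial P}\varphi_e$. The set $\mathcal B(x)$ consists of the edges of the black plaquette based at $x$, if there is one, and of the edges based at $x$ in the directions $3,\dots,d$. These sets partition the edges.

The terms containing $\varphi_P$ vanish on gradients. They are inserted to make $U_x$ coercive for all $\varphi$. Indeed, for $\varepsilon=0$ the bracket dominates $c_0\sum_{\mathcal B(x)}(1-\cos s\varphi_e)$ near $s\varphi=0$. It also does so on $\{s\varphi_P\in2\pi\mathbb Z\}$, by the eigenvalue computation above. By compactness it does so everywhere if $C_\Phi$ is large. Hence, for real $\varphi$ and $|\operatorname{Im}\varphi'|\le1/s$,
$$\operatorname{Re}U_x(\varphi+\varphi')\ge c_0r\sum_{e\in\mathcal B(x)}\operatorname{dist}(\varphi_e,2\pi\mathbb Z/s)^2-C_0r|\varphi'|^2-C\varepsilon|\varphi|^2,\tag{2.4}$$
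where the last two norms involve only edges near $x$. As $\varepsilon\to0$, $U_x$ converges locally uniformly to $\frac12\sum_{\mathcal B(x)}a_{*,e}\varphi_e^2$. Here $a_{*,e}$ is the entry, in the direction of $e$, of
$$a_*=r\operatorname{diag}(\cos\tfrac\Phi4,\cos\tfrac\Phi4,1,\dots,1).$$

**Step 3 (Current representation).** In Section 4 we write $\operatorname{Tr}e^{-T\mathsf H}$ as a sum over conserved integer currents in space-time. We then apply Poisson summation and a complex translation, following Fröhlich and Spencer [FS]. The result is a Gaussian divergence-free field, perturbed by a dilute gas of polymers with complex activities. Vortices are among these polymers.

**Step 4 (Renormalization).** The Gaussian field is integrated one scale at a time in Section 3. The scheme is that of Brydges and Yau [BY, Br]. The reblocking rule is adapted from [ABKM], and the decomposition of the covariance from [Ba].

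The Gaussian large-field regulators of these works are not suitable here, because the currents of a quantum gas have heavier than Gaussian tails. We use mixtures of real exponentials instead, whose Gaussian integrals can be computed without loss.

**Step 5 (Tuning and conclusion).** The flow has complex relevant couplings, while the Gaussian reference measure has only real parameters. In Section 5 we show that the self-adjointness and inversion symmetry of $H$, used on a torus of the current scale, control the couplings that cannot be tuned. This gives the partition function and the one-body density matrix at inverse temperatures proportional to $\ell$. Both theorems follow from these two quantities.

## 3. Renormalization of Gaussian currents

Space-time is $\mathbb X=(\mathbb R/T\mathbb Z)\times\Lambda$, with $T$ a multiple of $\ell$. Integrals over $\mathbb X$ include the sum over $\Lambda$, and $\nabla_0=\partial_\tau$. A *current* is a function $J=(\nu,\vec J):\mathbb X\to\mathbb R^D$. It is divergence free if $\partial_\tau\nu=\nabla^*\vec J$. For an antisymmetric field $\psi_{\mu\mu'}$ put $(\partial\psi)_\mu=\sum_{\mu'}\nabla^*_{\mu'}\psi_{\mu'\mu}$.

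Let $\ell_j=pL^j$. Scale $j$ is used only on tori with $\ell\ge\ell_{j+1}$.

### 3.1. Decomposition of the covariance

Let $\mathbf a=a_0\oplus a$ be a real symmetric matrix close to $\mathbf a_*=1\oplus a_*$. For $k=(\omega,k_1,\dots,k_d)$ put
$$\xi=(i\omega,e^{ik_1}-1,\dots,e^{ik_d}-1),\qquad\Delta=\xi^*\mathbf a\xi .$$
Let $\psi$ be Gaussian with covariance $(\mathbf a\wedge\mathbf a)/\Delta$ on the nonzero modes. Then $\partial\psi$ has covariance
$$\Sigma=\mathbf a-\mathbf a\xi\Delta^{-1}\xi^*\mathbf a\quad(k\ne0),\qquad\Sigma(0)=0,\qquad0\le\Sigma\le\mathbf a.$$
Its law is the Gaussian measure with weight $e^{-\frac12\langle J,\mathbf a^{-1}J\rangle}$ on divergence-free currents of mean zero.

**Lemma 3.1 (Finite range decomposition).** *There are Fourier multipliers $1=m_0\ge m_1\ge\dots\ge0$, continuous in $\mathbf a$, with $m_j(0)=1$. For $j\ge1$ the kernels of $m_j$ and $(m_{j-1}-m_j)/\Delta$ have range at most $\ell_j/8$, and*
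$$m_j(k)\le C(1+\ell_j|k|)^{-6D}.\tag{3.1}$$

*Proof.* Convolve $a_0^{-1}(\omega^2+\Omega^2)^{-1}$ with an even Schwartz probability density whose Fourier transform is supported in $[-1,1]$. By Taylor's formula the result is
$$G(\omega)=a_0^{-1}(\omega^2+\Omega^2)^{-1}\big(1+O((\omega^2+\Omega^2)^{-1})\big).$$
For a large fixed $\Omega$, the multiplier $\mathsf b=\Delta G$ has range one and satisfies $\mathsf b\ge c\min(|k|^2,1)$ and $0\le1-\mathsf b\le C/(1+\omega^2)$.

Let $P_n$ be the polynomial of degree $n-1$ with $P_n(\sin^2\alpha)=\sin^2(n\alpha)/(n\sin\alpha)^2$. Then $P_n(0)=1$ and $0\le P_n(\mathsf b)\le\min(1,1/(n^2\mathsf b))$. The multipliers
$$m_j=\prod_{i=1}^j\big[(1-\mathsf b)P_{n_i}(\mathsf b)\big]^{3D},\qquad n_i=\lfloor\ell_i/(100D)\rfloor,$$
have the stated properties, since $m_{j-1}-m_j$ is divisible by $\mathsf b$. $\square$

Up to an additive constant we can write $\psi=\psi_1+\dots+\psi_j+\psi_{>j}$ with independent terms, where $\psi_i$ has covariance $(\mathbf a\wedge\mathbf a)(m_{i-1}-m_i)/\Delta$. The covariance of $\partial\psi_i$ is $\Sigma_i=(m_{i-1}-m_i)\Sigma$. With $M_j=m_j\mathbf a$,
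$$\Sigma_{j+1}+M_{j+1}\le M_j,\qquad\operatorname{Cov}(\partial\psi_{>j})+\mathbf a\mathbb 1_{k=0}\le M_j.\tag{3.2}$$
By (3.1), the kernel of $M_j$ satisfies
$$|\nabla^\alpha M_j|\le C\ell_j^{-D-|\alpha|},\qquad|\alpha|\le4D,\quad j\ge1.\tag{3.3}$$

### 3.2. Activities and weights

We tile $\mathbb X$ by cubes of side $\ell_j$, called $j$-blocks. A $j$-polymer $X$ is a union of $|X|$ such blocks. Blocks are adjacent if they touch, also at a corner. We write $X^+$ for the $\ell_j/4$-neighborhood of $X$. A connected polymer is *small* if $|X|<2^{D+2}$, and *large* otherwise. A *box* is a product of intervals of length less than $\ell/2$.

An *activity* is a family of complex functions $K(X,J,\psi)$, indexed by connected polymers, with the following two properties.

* $K(X,J+\partial\psi',\psi+\psi')$ depends on $\psi'$ only through its restriction to $X^+$.
* If $X^+$ lies in a box, then $K(X,J,\psi)$ depends only on the restriction of $J$ to that box.

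The argument $\psi$ is needed only for vortices of size comparable to the torus. All bounds are uniform in it, and we usually suppress it. We extend $K$ multiplicatively over connected components and put $\mathcal Z(K)=\sum_XK(X)$, with $K(\emptyset)=1$.

Define $\|J\|_{0,m}=\sup|J|$ and, for $j\ge1$,
$$\|J\|_{j,m}=\max_{|\alpha|\le m}\ell_j^{D/2+|\alpha|}\sup|\nabla^\alpha J|.$$
Let $\|f\|_j^*$ be the norm dual to $\|\cdot\|_{j,2D}$. Then
$$\|J\|_{j,m}\le L^{-D/2}\|J\|_{j+1,m},\qquad\|f\|^*_{j+1}\le L^{-D/2}\|f\|^*_j.\tag{3.4}$$
A *$j$-weight on $X$* is a function
$$w(J)=\int e^{\langle f,J\rangle}\mu(df),$$
where $\mu$ is a positive measure on real functionals supported in $X^+$. For $j=0$ we require $f\in L^2$. The *mass* of $w$ is
$$\int\exp\Big(\tfrac12\langle f,M_jf\rangle+\|f\|_j^*\Big)\mu(df).$$
Weights are convex, so $w(tJ)\le w(0)+w(J)$ for $0\le t\le1$.

For a function $F$ of $J$, put $|F|_{j,J}=\sum_{k=0}^3\|F^{(k)}(J)\|/k!$, where the derivatives are measured in the norm $\|\cdot\|_{j,D}$. This seminorm is submultiplicative. Let $\|F\|_{j,X}$ be the infimum of the masses of the $j$-weights on $X$ with $|F|_{j,J}\le w(J)$ for all $J$. Finally,
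$$\|K\|_j=\sup_{X\text{ connected}}\Gamma^{|X|}\|K(X)\|_{j,X},\qquad\Gamma=2^{(3L)^D+4}.$$

Polynomials are absorbed by the following weight. For a $(j+1)$-block $B$, let $\|J\|_B$ be the norm $\|J\|_{j+1,D}$ restricted to the $\ell_{j+1}/6$-neighborhood of $B$. Let $G_B(J)$ be the average of
$$2\cosh\big(\ell_{j+1}^{D/2+|\alpha|}\nabla^\alpha J_\mu(z)\big)$$
over the points $z$ of this neighborhood, the components $\mu$, and $|\alpha|\le2D$. The one-dimensional Sobolev inequality in each coordinate, followed by Jensen's inequality, gives
$$e^{c\|J\|_B}\le G_B(J).\tag{3.5}$$
Given a deterministic current $J'$ with $\|J'\|_{j,2D}\le1/2$, we write
$$\mathbb E'F(J,\psi)=\mathbb EF(J+J'+\partial\psi_{j+1},\psi+\psi_{j+1}).$$
Until Section 5.3 we take $J'=0$.

**Lemma 3.2 (Integration of weights).** *Let $w_i$ be $j$-weights on mutually non-touching polymers, and let $Y$ be a $(j+1)$-polymer. Then $\mathbb E'(\prod_iw_i)\prod_{B\subset Y}G_B$ is a $(j+1)$-weight. Its mass is at most $C^{|Y|}$ times the product of the masses of the $w_i$.*

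*Proof.* It suffices to treat single exponentials. Let $f=\sum f_i$ come from the $w_i$, and let $f'=\sum f'_B$ come from the $G_B$. The logarithm of the new mass is
$$\langle f,J'\rangle+\tfrac12\langle f,\Sigma_{j+1}f\rangle+\tfrac12\langle f+f',M_{j+1}(f+f')\rangle+\|f+f'\|^*_{j+1}.$$
We have $\|f'\|^*_{j+1}\le|Y|$. The finite range of $M_{j+1}$ and (3.3) give $\|M_{j+1}f'\|_{j+1,2D}\le C$. By (3.2) and (3.4), the expression above is at most
$$\tfrac12\langle f,M_jf\rangle+\big(\tfrac12+CL^{-D/2}\big)\|f\|_j^*+C|Y|.$$
For large $L$ the coefficient in parentheses is at most one. Finally $\langle f,M_jf\rangle=\sum_i\langle f_i,M_jf_i\rangle$, by finite range. $\square$

The activities below also have, for each $R$, a dominating weight whose mass stays finite when $\|f\|^*_j$ is replaced by $R\|f\|_j^*$. This is checked at scale zero in Section 4.2, and the proof just given shows that it is inherited. It makes all Gaussian integrals converge locally uniformly in $J$ and justifies differentiating them.

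### 3.3. One renormalization step

For a small $j$-polymer $X$, call its lexicographically first block the *anchor*, and let $\pi(X)$ be the $(j+1)$-block containing the anchor. For large $X$, let $\pi(X)$ be the smallest $(j+1)$-polymer containing $X$. For disconnected $X$, take the union over components.

If $X$ is large, then
$$|\pi(X)|\le|X|/2.\tag{3.6}$$
Indeed, $X$ is covered by a walk through at most $2|X|$ blocks, and any $L$ consecutive ones meet at most $2^D$ blocks of the next scale. Thus $|\pi(X)|\le2^D(2|X|/L+1)$.

Let $K$ be invariant under block translations. For a $j$-block $b$, let $F_b$ be the sum of $\mathbb E'K(X)$ over the small $X$ with anchor $b$. There are unique vectors $c_\alpha$, independent of $b$, such that
$$F_b'(0)J=\sum_{|\alpha|<D}c_\alpha\cdot\int_b\nabla^\alpha J\tag{3.7}$$
whenever $J$ is a polynomial of degree less than $D$ near $b$. This is a triangular system, and by scaling $|c_\alpha|\le C\ell_j^{|\alpha|-D/2}\|K\|_j/\Gamma$. For a $(j+1)$-block $B$ put
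$$\mathsf e(B,J)=\sum_{b\subset B}F_b(0)+\sum_{1\le|\alpha|<D}c_\alpha\cdot\int_B\nabla^\alpha J,$$
and define
$$K_+(U)=\sum_{\pi(X)\cup Y=U}\mathbb E'K(X)\prod_{B\subset Y}\big(e^{-\mathsf e(B)}-1\big).\tag{3.8}$$
Here $X$ runs over $j$-polymers and $Y$ over $(j+1)$-polymers.

We have $X^+\subset\pi(X)^+$, and $\psi_{j+1}$ has range $\ell_{j+1}/8$. Hence (3.8) factorizes over the components of $U$ and defines an activity. The derivative terms in $\mathsf e$ sum to zero over the torus, so
$$\mathbb E'\mathcal Z(K)=\exp\Big(\sum_B\mathsf e(B,0)\Big)\mathcal Z(K_+).\tag{3.9}$$

Call a translation invariant activity $Q$ *quadratic* if it lives on single blocks and is a polynomial of degree at most two in $J$. For constant currents $z\in\mathbb R^D$ put
$$[Q](z)=\ell_j^{-D}\big(Q(b,z)-Q(b,0)\big).$$
If $\mathfrak p$ is a polynomial on $\mathbb R^D$ with linear part $\mathfrak p^{(1)}$ and quadratic part $\mathfrak p^{(2)}$, we write $|\mathfrak p|_j=\ell_j^{D/2}|\mathfrak p^{(1)}|+|\mathfrak p^{(2)}|$ and $Q_{\mathfrak p}(B,J)=\int_B\mathfrak p(J)$.

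**Proposition 3.3 (Contraction).** *Let $\mathcal L$ be the linear part of $K\mapsto K_+$. Then, for $\|K\|_j\le1/C_L$,*
$$\|\mathcal LK\|_{j+1}\le C_L\|K\|_j,\qquad\|K_+-\mathcal LK\|_{j+1}\le C_L\|K\|_j^2.\tag{3.10}$$
*If $Q$ is quadratic, so is $\mathcal LQ$, and $[\mathcal LQ]=[Q]$. For $j\ge1$, the polynomial*
$$\mathfrak h(K)(z)=\ell_j^{-D}\big(F_b'(0)z+\tfrac12F_b''(0)(z,z)\big)$$
*satisfies $|\mathfrak h(K)|_j\le C\|K\|_j$, $\mathfrak h(Q)=[Q]$ and*
$$\|\mathcal LK-Q_{\mathfrak h(K)}\|_{j+1}\le\tfrac14\|K\|_j.\tag{3.11}$$

*Proof.* By (3.5), $|e^{-\mathsf e(B)}-1|_{j+1,J}\le C_L\|K\|_jG_B(J)$. After subtracting the linear term $-\mathsf e(B)$, the same bound holds with $\|K\|_j^2$.

Consider a term of (3.8), and let $m$ be the number of components of $X$ plus $|Y|$. By Lemma 3.2 and (3.6), its norm is at most $(C_L\|K\|_j)^m\Gamma^{-2|U|}$. There are at most $(\Gamma/8)^{|U|}$ terms. This proves (3.10), with
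$$\mathcal LK(U)=\sum_{X\text{ connected},\ \pi(X)=U}\mathbb E'K(X)-\mathbb 1_{|U|=1}\,\mathsf e(U).$$
Gaussian convolution changes a quadratic polynomial only by a constant. The statements about $Q$ follow.

Each large $X$ contributes at most $\Gamma^{-2|U|}\|K\|_j$ to the norm of $\mathcal LK(U)$. Together they contribute at most $\frac18\|K\|_j$ to (3.11).

The small polymers contribute, for each block $B$, the sum over $b\subset B$ of
$$F_b(J)-F_b(0)-\sum_{|\alpha|<D}c_\alpha\cdot\int_b\nabla^\alpha J-\frac{1}{2\ell_j^{D}}\int_bF_b''(0)\big(J(z),J(z)\big)\,dz.\tag{3.12}$$
We have $|F_b|_{j,J}\le w(J)$, where $w$ is a sum of at most $C$ integrated weights. By Lemma 3.2, $(w(J)+w(0))G_B(J)$ has mass at most $C\|K\|_j/\Gamma$.

The function $F_b$ depends only on $J$ within distance $C\ell_j$ of $b$. Multiply $J$ by a smooth cut-off at that scale. In the norm $\|\cdot\|_{j,D}$ we then have three bounds:

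* $J$ is bounded by $CL^{-D/2}\|J\|_B$;
* $J-J(z)$, for $z\in b$, is bounded by $CL^{-D/2-1}\|J\|_B$;
* $J$ minus its lattice Taylor polynomial of degree $D-1$ is bounded by $CL^{-3D/2}\|J\|_B$.

The same bounds apply to the directions of differentiation.

Split (3.12) into the third order Taylor remainder of $F_b$, a linear part and a quadratic part. By the first bound and the convexity of $w$, the remainder gains a factor $L^{-3D/2}$. By (3.7) and the third bound, so does the linear part. By the first two bounds, the quadratic part gains $L^{-D-1}$. Therefore
$$|(3.12)|_{j+1,J}\le CL^{-D-1}(1+\|J\|_B)^3\big(w(J)+w(0)\big).$$
Use (3.5) and sum over the $L^D$ blocks $b$. The contribution to (3.11) is at most $CL^{-1}\|K\|_j\le\frac18\|K\|_j$. $\square$

## 4. Current representation of the Bose gas

Let $\mathcal P$ be the real vector space of polynomials spanned by $z_0$, $z_0^2$ and $z_iz_l$ with $1\le i,l\le d$. An element $\mathfrak p\in\mathcal P$ with $|\mathfrak p|_0\le\kappa$ determines $\mathbf a=a_0\oplus a$ and $\lambda\in\mathbb R$ through
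$$\mathfrak p(z)=\tfrac12z\cdot(\mathbf a^{-1}-\mathbf a_*^{-1})z+\lambda z_0.$$
For each such $\mathfrak p$ we derive an exact representation of the same trace.

### 4.1. One unit of time

Let $W_x$ be independent standard Brownian motions on $[0,1]$. The coefficients of $\mathsf H$ are smooth and bounded, so Itô's formula gives
$$\langle e_n,e^{-\mathsf H}e_{n'}\rangle=\int d\vartheta\ \mathbb E\exp\Big(i(\nu'-\nu)\cdot\vartheta+i\nu'\cdot W(1)+\sum_x\mathcal A_x\Big),\tag{4.1}$$
$$\mathcal A_x=i\int_0^1b_x\,dW_x+\int_0^1\big(\tfrac12b_x^2-U_x\big)d\tau .$$
Here $d\vartheta$ is the normalized Haar measure, $\nu,\nu'$ correspond to $n,n'$, and $b_x,U_x$ are evaluated at $\nabla(\vartheta+W(\tau))$.

We take $\bar\vartheta=\vartheta+\int_0^1W$ as the integration variable and put $Y=W-\int_0^1W$. The argument of $b_x$ and $U_x$ becomes $\varphi(\tau)=\varphi+\nabla Y(\tau)$ with $\varphi=\nabla\bar\vartheta$. The explicit phase in (4.1) becomes
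$$(\nu'-\nu)\cdot\bar\vartheta+\int_0^1\nu_{\rm lin}\cdot dW,\qquad\nu_{\rm lin}(\tau)=(1-\tau)\nu+\tau\nu'.$$
From now on $\varphi$ is an independent variable on the edges. The Itô integral is defined by taking the factors $e^{\pm is\varphi_e(0)}$ out of it.

Let $\chi$ be the convolution of $\mathbb 1_{[-\pi/s,\pi/s]}$ with the standard Gaussian. It is entire, and its translates by $2\pi\mathbb Z/s$ sum to one. Write $\varphi_x\in\mathbb R^d$ for the variables on the edges based at $x$, and set
$$F_x^{(1)}=\tfrac12\int_0^1\varphi_x(\tau)\cdot(a-a_*)\varphi_x(\tau)\,d\tau,$$
$$F_x=e^{\mathcal A_x+F^{(1)}_x}\prod_{e\in\mathcal B(x)}\chi(\varphi_e)\,e^{\frac12a_{*,e}\int_0^1\varphi_e(\tau)^2d\tau},\qquad F_x^{(2)}=F_x-1-F_x^{(1)}.$$
Since $\int_0^1Y=0$,
$$\prod_e\chi(\varphi_e)\,e^{\sum_x\mathcal A_x}=e^{-\frac12\varphi\cdot a\varphi}\,e^{-\frac12\int\nabla Y\cdot a\nabla Y}\prod_xF_x.$$
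The middle factor equals
$$\mathbb E_\perp\exp\Big(i\int_0^1\Big(\int_0^\tau\nabla^*\vec J_\perp\Big)\cdot dW(\tau)\Big),$$
where $\vec J_\perp$ is a white noise of covariance $a$ with its time average removed.

Expand the periodic function of $\varphi$ in (4.1) in the Fourier modes $e^{-iI\cdot\varphi}$, $I_e\in s\mathbb Z$, and use $\chi$ to unfold the coefficients into integrals over the real line. The integral over $\bar\vartheta$ imposes $\nabla^*I=\nu'-\nu$. We obtain
$$\langle e_n,e^{-\mathsf H}e_{n'}\rangle=\mathrm{const}^{|\Lambda|}\sum_{\nabla^*I=\nu'-\nu}\mathbb E_\perp\Big[e^{-\frac12I\cdot a^{-1}I-\frac12\int\nu(\tau)^2}\sum_{S\subset\Lambda}\widehat F_S\big(I,\nu(\cdot)\big)\Big].\tag{4.2}$$
Here $\vec J=I+\vec J_\perp$ and $\nu(\tau)=\nu+\int_0^\tau\nabla^*\vec J$. Moreover $\widehat F_S$ is the transform of $\prod_{x\in S}(F_x-1)$, defined by
$$\widehat F(I,\nu)=e^{\frac12I\cdot a^{-1}I+\frac12\int\nu^2}\ \mathbb E\big[e^{iI\cdot\varphi+i\int\nu\cdot dW}F\big],$$
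where the $\varphi_x$ are independent Gaussians of covariance $a^{-1}$.

Let $S^1$ be the set of sites within sup-distance one of $S$. By independence, $\widehat F_S$ depends only on the variables in $S^1$, and it factorizes over sets whose neighborhoods are disjoint. Let $\nu^\flat_x$ be the projection of $\nu_x$ on the affine functions in $L^2(0,1)$, and put
$$v_x=(a^{-1/2}I_x,\ a_0^{-1/2}\nu_x^\flat)\in\mathbb R^{d+2}.$$

**Lemma 4.1 (Bound on the transform).** *Let $F=\prod_{x\in S}F_x^{(o_x)}$ with $o_x\in\{1,2\}$. Then $\widehat F$ is entire. If $|\operatorname{Im}I_x|+\|\operatorname{Im}\nu_x\|_2\le C_0$ for all $x$, then*
$$|\widehat F(I,\nu)|\le(C\kappa)^{\sum o_x}\prod_{x\in S^1}\exp\Big(\tfrac12I_x\cdot a^{-1}I_x+\tfrac12\|\nu_x\|_2^2-\eta|v_x|\Big),$$
*where the right side is evaluated at the real parts.*

*Proof.* For $x\in S^1$, translate the white noise $(a^{1/2}\varphi_x,\dot W_x)$ by $2i\eta$ times the unit vector along $\operatorname{Re}(a^{-1/2}I_x,\nu_x^\flat)$. This is the analytic continuation of the Cameron–Martin formula, and it is justified by the bounds that follow. It produces the factors $Ce^{-\eta|v_x|}$. It remains to bound
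$$\mathbb E\prod_{x\in S^1}e^{|\operatorname{Im}I_x\cdot\varphi_x|+|\int\operatorname{Im}\nu_x\,dW_x|}\prod_{x\in S}|F_x^{(o_x)}|\tag{4.3}$$
by $(C\kappa)^{\sum o_x}$, where the $F_x^{(o_x)}$ have translated arguments.

The translated $\chi$ is bounded by $Ce^{-(|\varphi_e|-\pi/s)_+^2/2}$. Together with (2.4), this gives
$$|F_x|\le C\exp\Big(\sum_{e\in\mathcal B(x)}\big(\tfrac12a_{*,e}-c_0r\big)\varphi_e^2+C_0r\sup|W|^2+C(\kappa+\sqrt\varepsilon)\big(|\varphi|^2+|\mathcal M|\big)\Big).$$
Only variables near $x$ occur here. The vector $\mathcal M$ collects the stochastic integrals $s^{-1}\int(1-e^{is(W_y-W_x)})dW_x$, with translated paths in the integrand. Their quadratic variations are at most $C(1+\sup|W|^2)$, so they have small exponential moments, uniformly in $s$.

Put
$$Z_x^{(o)}=F_x^{(o)}\exp\Big(-\sum_{e\in\mathcal B(x)}\big(\tfrac12a_{*,e}-c_0r\big)\varphi_e^2\Big),$$
and absorb the inverse of this exponential in the law of $\varphi$. At the cost of a factor $C^{|S|}$, this replaces $F_x^{(o_x)}$ by $Z_x^{(o_x)}$ in (4.3), with independent $\varphi_e$ of variance $1/(c_0r)$.

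Distinct sites that are congruent modulo $4$ involve independent variables. By Hölder's inequality, (4.3) is at most $C^{|S|}\prod_x\|Z_x^{(o_x)}\|_{L^m}$ with $m=2\cdot4^d$.

We fix $r$ so small that $e^{C_0r\sup|W|^2}\in L^{4m}$. Then the $Z_x^{(o)}$ are bounded in $L^{2m}$. As $\varepsilon\to0$, $F_x$ converges in probability to $\exp F_x^{(1)}$, uniformly in $\mathfrak p$ and in the translation. Since $|a-a_*|\le C\kappa$, it follows that $\|Z_x^{(o)}\|_{L^m}\le C\kappa^o$ once $\varepsilon$ is small. $\square$

The sum over occupation numbers is restricted to $n_x\ge0$. We impose this restriction by the analytic function
$$\Theta(z)=1-\sum_{k=-\infty}^{-1}\frac{\sin\pi(z-k)}{\pi(z-k)\cosh\big(s(z-k)/C_0\big)},$$
which equals $\mathbb 1_{z\ge0}$ on the integers. For $|\operatorname{Im}\nu|\le C_0$, summing a geometric series gives
$$|\Theta(\rho_x+\nu/s)-1|\le\frac Cs\exp\Big(\frac{\pi C_0-s^2\rho_x/C_0}s\Big)e^{|\operatorname{Re}\nu|}\le\kappa^2e^{|\operatorname{Re}\nu|}.\tag{4.4}$$
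The last step uses $s^2\rho\to\infty$ and $s\to0$.

### 4.2. The initial activity

A *cell* is a set $[k,k+1)\times\{x\}$ with $k\in\mathbb Z$. For any current $J$, define in each cell
$$I=\int\vec J\,d\tau,\qquad\nu^{\rm in}=\int\big(\nu-(k+1-\tau)\nabla^*\vec J\big)d\tau,\qquad\nu^\perp=\mathcal T\nabla^*\vec J,\qquad\tilde\nu=\nu^\flat+\nu^\perp .$$
The operator $\mathcal T$ takes a primitive in time and then projects off the affine functions. It is Hilbert–Schmidt and annihilates constants. If $J$ is divergence free in the cell, then $\tilde\nu=\nu$ and $\nu^{\rm in}=\nu(k+)$. These definitions also make sense for the Gaussian currents of Section 3.1.

The cells are the vertices of a $D$-dimensional discrete torus. To $J$ we associate the lattice current
$$\underline J=(\rho_x+\nu^{\rm in}/s,\ I/s).$$
To $\psi$ we associate the plaquette function $\underline\psi$ with values $s^{-1}\psi_{0i}(k)$ and $s^{-1}\int_k^{k+1}\psi_{il}$. Then $\underline{J+\partial\psi}=\underline J+\partial\underline\psi$, where $\partial$ on the right is the lattice boundary operator.

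Multiplying $T$ copies of (4.2) expresses $\operatorname{Tr}e^{-T\mathsf H}$ as a sum over divergence-free integer currents $\underline J$. Let $Z(\bar J)$ be the part of this sum in which $J$ has space-time mean $\bar J=(\bar\nu,\bar I)$. We allow any particle number here, so that
$$\bar\nu=s(N/|\Lambda|-\rho),\qquad\bar I\in(s\ell/|\mathbb X|)\,\mathbb Z^d.\tag{4.5}$$

**Proposition 4.2 (Polymer representation).** *There is a translation invariant activity $K_0$ at scale zero such that*
$$Z(\bar J)=\mathcal N\,e^{-|\mathbb X|(\frac12\bar J\cdot\mathbf a^{-1}\bar J+\lambda\bar\nu)}\ \mathbb E\,\mathcal Z(K_0)(\bar J+\partial\psi,\ \psi_*+\psi).\tag{4.6}$$
*Here $\mathcal N>0$ does not depend on $\bar J$, and $\psi_*$ is a random field independent of $\psi$. If $X^+$ lies in a box, $K_0(X)$ does not depend on the torus. There is a quadratic activity $Q_0$ with*
$$\|Q_0\|_0\le C_L\kappa,\qquad\|K_0-Q_0\|_0+\big|[Q_0]-\mathfrak p\big|_0\le C_L\kappa^2.\tag{4.7}$$

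*Proof.* **Poisson summation.** In each cell put
$$E^{(1)}=\int\Big(\tfrac12(a_0^{-1}-1)\tilde\nu^2+\lambda\tilde\nu\Big)d\tau,\qquad E=e^{E^{(1)}}=1+E^{(1)}+E^{(2)}.$$
Up to the factor $\mathrm{const}^{|\mathbb X|}e^{-\lambda\bar\nu|\mathbb X|}$, the weight of $\underline J$ is
$$\mathbb E_\perp\Big[e^{-\frac12\sum I\cdot a^{-1}I-\frac1{2a_0}\int\nu^2}\,\mathcal W(J)\Big],\qquad\mathcal W(J)=\prod_{\rm cells}\big(\Theta(\rho_x+\nu^{\rm in}/s)\,E\big)\sum_S\widehat F_S(I,\tilde\nu).$$
Now $S$ is a set of cells, and $\widehat F_S$ is the product over time intervals. By Lemma 4.1 and (4.4), this weight is analytic in a tube around the real lattice currents and decays exponentially there.

The integer currents of mean $\bar J$ have the form $\underline J_*+\partial\underline\psi$, with $\underline J_*$ fixed and $\underline\psi$ integer. Poisson's formula replaces their sum by an integral over real currents, with a factor $\sum_qe^{2\pi i\langle q,\underline\psi\rangle}$. Here $q$ runs over the integer plaquette functions orthogonal to $\ker\partial$.

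In the term $q$, translate $\underline\psi$ by $is^{-1}\operatorname{sgn}q$. This produces a factor $e^{-2\pi|q|_1/s}$. It replaces $J$ by $J+iJ_q$, where $|J_q|\le2D$ and $J_q$ is supported next to $q$. In each cell, the time component of $J_q$ is affine and its spatial part is constant.

We extend the sum to all closed $q$ by adding to $\underline\psi$ an independent element of $\ker\partial$, uniformly distributed modulo integers. The additional terms average to zero. This also makes the additive constant in $\psi$ immaterial.

Together with $\mathbb E_\perp$, the integral over real currents is the Gaussian integral of Section 3.1, centered at $\bar J$. We obtain (4.6) with
$$\mathcal Z(K_0)=\sum_{q\text{ closed}}e^{-2\pi|q|_1/s}\,e^{2\pi i\langle q,\underline\psi\rangle}\,e^{\frac12\langle J_q,\mathbf a^{-1}J_q\rangle-i\langle J_q,\mathbf a^{-1}J\rangle}\,\mathcal W(J+iJ_q).\tag{4.8}$$
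The field $\psi_*$ is such that the two arguments in (4.6) satisfy $\underline J=\underline J_*+\partial\underline\psi$.

Split $q$ into connected components, two plaquettes being connected if they lie in a common three-cube. Each component $q'$ is closed. Suppose that $q'$ lies in a box. Since $D\ge3$, the lattice Poincaré lemma [FS] gives an integer edge function $\mathsf m$ with $d\mathsf m=q'$. It is supported within distance one of the smallest box containing $q'$, and $|\mathsf m|_1\le C^{|q'|_1}$. We choose $\mathsf m$ covariantly under translations, and replace the phase of $q'$ by the equal quantity $e^{2\pi i\langle\mathsf m,\underline J\rangle}$.

**Definition of $K_0$.** In the term of (4.8) labelled by $(q,S)$, expand $F_x-1=F_x^{(1)}+F_x^{(2)}$ and $\Theta=1+(\Theta-1)$. Expand $E=1+E^{(1)}+E^{(2)}$ only in the cells outside $S^1$.

The *support* of a resulting term consists of the cells that carry a factor $F^{(o)}$, $E^{(o)}$ or $\Theta-1$, or a plaquette with $q\ne0$. Its *order* counts $o$ for each $F^{(o)}$ or $E^{(o)}$, and $2$ for each factor $\Theta-1$ and each unit of $|q|_1$. Let $K_0(X)$ be the sum of the terms whose support meets exactly the blocks of $X$. This factorizes over the components of $X$ and has the two locality properties of an activity.

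**Bounds.** Apply Lemma 4.1 and (4.4), and use Cauchy's estimates for derivatives in $J$. Derivatives of the vortex phases cost at most $s^{-3}C^{|q|_1}$, which $e^{-2\pi|q|_1/s}$ absorbs. On $S^1$, the unexpanded factors $E$ turn the growth in Lemma 4.1 into
$$\exp\big(\tfrac12|v|^2+\tfrac1{2a_0}\|\nu^\perp\|_2^2\big).$$
In the other cells the growth is slower. Hence a term of order $o$ has seminorm $|\cdot|_{0,J}$ at most
$$(C\kappa)^o\prod\exp\Big(\tfrac12|v|^2-\tfrac\eta2|v|+\|\nu^\perp\|_2^2+|\nu^{\rm in}|\Big).\tag{4.9}$$
The product runs over the at most $Co$ cells near its support.

To dominate (4.9) by a weight, we use $e^{|t|}\le e^t+e^{-t}$ and
$$e^{\frac12|v|^2-\frac\eta2|v|}\le C\int_{\mathbb R^{d+2}}e^{\zeta\cdot v-\frac12|\zeta|^2-\frac\eta2|\zeta|}d\zeta,\qquad e^{\|\nu^\perp\|_2^2}=\mathbb E\,e^{\sqrt2\langle\zeta',\nabla^*\vec J\rangle}.$$
Here $\zeta'$ is Gaussian in $L^2(0,1)$, with the trace class covariance $\mathcal T^*\mathcal T$.

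The components of the vectors $v$ are orthonormal functionals for the form $M_0=\mathbf a$. They are orthogonal to the functionals containing $\zeta'$, because $\zeta'$ has mean zero. The total functional $f$ therefore satisfies
$$\tfrac12\langle f,M_0f\rangle+\|f\|_0^*\le\sum_{\rm cells}\Big(\tfrac12|\zeta|^2+C_0r\|\zeta'\|_2^2+C'\big(1+|\zeta|+\|\zeta'\|_2\big)\Big),$$
where $C'$ does not depend on $\eta$. For small $r$ and $\eta>4C'$, the mass is at most $(C\kappa)^o$.

A term contributing to $K_0(X)$ has order at least $|X|$. Summing, the terms of order at least two have norm at most $C_L\kappa^2$.

For fixed $s$, the functions $b_x,U_x$ are bounded in every strip and $\chi$ has Gaussian decay. Thus (4.9) holds for arbitrarily large $\eta$ if the smallness of the prefactor is given up. This is the finiteness property stated after Lemma 3.2.

**Terms of order one.** The transform of $F_x^{(1)}$ is a quadratic polynomial with coefficients $O(\kappa)$. Replacing the neighboring factors $E$ by one costs $O(\kappa^2)$ in the bound (4.9). Let $Q_0(b)$ be the sum of $\widehat{F^{(1)}}+E^{(1)}$ over the cells of $b$. On a constant current $(z_0,\vec z)$, the transform equals a constant plus
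$$-\tfrac12\vec z\cdot a^{-1}(a-a_*)a^{-1}\vec z=\tfrac12\vec z\cdot(a^{-1}-a_*^{-1})\vec z+O(\kappa^2|\vec z|^2).$$
This proves (4.7). $\square$

## 5. Excitation spectrum and condensation

Let $K_{j+1}=(K_j)_+$, and denote the corresponding function $\mathsf e$ by $\mathsf e_{j+1}$. Define
$$Q_1=\mathcal LQ_0,\qquad R_j=K_j-Q_j,\qquad Q_{j+1}=\mathcal LQ_j+Q_{\mathfrak h(R_j)},\qquad\mathfrak p_j=[Q_j]\qquad(j\ge1).$$
Then $\mathfrak p_{j+1}=\mathfrak p_j+\mathfrak h(R_j)$. By locality and finite range, $Q_j$, $\mathfrak h(R_j)$ and $\mathsf e_j$ do not depend on the torus. From now on, norms of $K_j$ and $R_j$ are suprema over all tori with $\ell\ge\ell_{j+1}$.

By (3.9), the expectation in (4.6) equals
$$e^{|\mathbb X|\mathsf f_j}\ \mathbb E\,\mathcal Z(K_j)(\bar J+\partial\psi_{>j}),\tag{5.1}$$
where $\mathsf f_j\in\mathbb C$ depends neither on $\bar J$ nor on the torus.

### 5.1. Choice of the reference Gaussian

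Let $\Pi$ be the projection onto $\mathcal P$ that takes the real part of a polynomial and symmetrizes it under $\vec z\mapsto-\vec z$.

**Lemma 5.1 (Symmetry controls the other couplings).** *If $j\ge1$ and $\|Q_j\|_j+\|R_j\|_j\le1/C_L$, then*
$$|\mathfrak p_j-\Pi\mathfrak p_j|_j\le C_L\big(\|R_j\|_j+\|Q_j\|_j^2\big).$$

*Proof.* Replace $\nabla\vartheta$ by $\nabla\vartheta+k$ in (2.3), with a constant $k\in\mathbb R^d$. The trace becomes $\sum_{\bar I}e^{-i|\mathbb X|k\cdot\bar I}Z(\bar\nu,\bar I)$. On the other hand, this replacement adds a constant to $A$ in (1.1). By self-adjointness and (1.2), the trace is real and even in $k$. Hence $Z(\bar\nu,\bar I)$ is real and even in $\bar I$.

Apply this on the torus with $T=\ell=\ell_{j+1}$, which has $L^D$ blocks. For $|\bar J|\le\ell_j^{-D/2}$ we have $|\langle f,\bar J\rangle|\le\|f\|_j^*$. By (3.2), the expectation of a product of weights at $\bar J+\partial\psi_{>j}$ is then at most the product of their masses. Therefore
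$$\mathbb E\,\mathcal Z(K_j)(\bar J+\partial\psi_{>j})=1+\mathsf z+|\mathbb X|\,\mathfrak p_j(\bar J)+O_L\big(\|R_j\|_j+\|Q_j\|_j^2\big),$$
where $\mathsf z=O_L(\|Q_j\|_j)$ does not depend on $\bar J$.

By (4.6) and (5.1), the left side is even in $\bar I$, and the ratio of any two of its values is real. It follows that $|\mathbb X|(\mathfrak p_j-\Pi\mathfrak p_j)$ is constant, up to the stated error, on the points of the grid (4.5) with $|\bar J|\le\ell_j^{-D/2}$. The mesh of this grid is at most $s\ell_j^{-D/2}$. The coefficients of a quadratic polynomial without constant term are bounded by its oscillation on such a grid, which proves the claim. $\square$

**Proposition 5.2 (Global flow).** *There is $\mathfrak p\in\mathcal P$ with $|\mathfrak p|_0\le\kappa$, independent of the volume, such that $\|K_j\|_j\le C_L\kappa2^{-j}$ for all $j$.*

*Proof.* By (3.10) and (4.7), $\|Q_1\|_1\le C_L\kappa$ and $\|R_1\|_1\le C_L\kappa^2$. Proposition 3.3 gives
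$$\|Q_{j+1}\|_{j+1}\le\tfrac14\|Q_j\|_j+C_L\big(|\mathfrak p_j|_j+\|R_j\|_j\big),\qquad\|R_{j+1}\|_{j+1}\le\tfrac14\|R_j\|_j+C_L\|K_j\|_j^2.$$
Suppose that $|\Pi\mathfrak p_i|_i\le2\kappa2^{-i}$ for $1\le i<j$. For small $\kappa$, induction using Lemma 5.1 shows that $|\mathfrak p_i|_i\le3\kappa2^{-i}$ for these $i$, and that
$$\|Q_j\|_j\le C_L\kappa2^{-j},\qquad\|R_j\|_j+|\mathfrak h(R_j)|_j\le C_L\kappa^22^{-j}.\tag{5.2}$$

Under this hypothesis, $\mathfrak p_j$ and $\mathfrak h(R_j)$ are continuous in $\mathfrak p$. Indeed, they are obtained by finitely many Gaussian integrations of functions that are continuous in $\mathfrak p$. The integrands are dominated by products of the explicit weights of Sections 3.2 and 4.2. The integrals of these weights are continuous in $\mathfrak p$, so the generalized dominated convergence theorem applies.

Let $\phi:[0,\infty)\to[0,1]$ be continuous, equal to one on $[0,1]$ and zero on $[2,\infty)$. Put $\phi_j=\prod_{i=1}^j\phi(2^i|\Pi\mathfrak p_i|_i/\kappa)$, stopping the flow as soon as a factor vanishes. The map
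$$\mathfrak p\longmapsto\mathfrak p-\Pi\mathfrak p_1-\sum_{j\ge1}\phi_j\,\Pi\mathfrak h(R_j)$$
is continuous on the ball $|\mathfrak p|_0\le\kappa$. By (4.7) and (5.2), its values have norm at most $C_L\kappa^2$. Brouwer's theorem gives a fixed point.

At the fixed point, suppose that $\phi_i=1$ for $i<j$. Then $\Pi\mathfrak p_j=-\sum_{i\ge j}\phi_i\Pi\mathfrak h(R_i)$. Since $|\cdot|_j\le|\cdot|_i$ for $i\ge j$,
$$|\Pi\mathfrak p_j|_j\le C_L\kappa^22^{-j}\le\kappa2^{-j},$$
so that $\phi_j=1$. Thus (5.2) holds for all $j$. $\square$

We fix this $\mathfrak p$ for the rest of the paper.

### 5.2. Convergence of the spectrum

*Proof of Theorem 1.2.* Let $T=\beta\ell$ with $\beta\in\mathbb N$ fixed. Choose $j$ with $\ell_{j+1}\le\ell<\ell_{j+2}$. The torus has at most $\beta L^{2D}$ blocks, and $2^{-j}\le C_L\ell^{-\sigma}$ for some $\sigma>0$. Since $N=\lfloor\rho|\Lambda|\rfloor$, we have $|\bar\nu|\le s\ell^{-d}\le s\ell_j^{-D/2}$.

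Consider the Gaussian factor $e^{-\frac12|\mathbb X|\bar I\cdot a^{-1}\bar I}$ in (4.6). The ratio of the mesh (4.5) to its width is $O(\ell^{(1-d)/2})$. By Poisson summation, its Riemann sum over any translate of the grid equals its integral, up to a factor $1+O(e^{-c\ell})$. In particular, completing the square, the average of $e^{\langle f,\bar I\rangle}$ against this discrete Gaussian is at most
$$2\exp\big(\tfrac12\langle f,\mathbf a\mathbb 1_{k=0}f\rangle\big).$$
By the second inequality in (3.2), the average over $\bar I$ of $\mathbb E\mathcal Z(K_j)$ in (5.1) is therefore
$$1+O_{L,\beta}(\|K_j\|_j)=1+O_{L,\beta}(\ell^{-\sigma}).\tag{5.3}$$

It remains to compute $\mathcal N\sum_{\bar I}e^{-\frac12|\mathbb X|\bar J\cdot\mathbf a^{-1}\bar J}$. Replace the sum by an integral. The result is the product of $T$ copies of (4.2) with $\mathcal W=1$, with all sums over integers replaced by Lebesgue integrals at fixed $N$.

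In this integral, $\vec J$ is a white noise of covariance $a$. Hence $\nu$ is a Brownian loop of covariance $\nabla^*a\nabla$ on the hyperplane $\sum_x\nu_x=|\Lambda|\bar\nu$, weighted by $\exp(-\frac1{2a_0}\int\nu^2)$. By the Feynman–Kac formula, the integral is a partition function of harmonic oscillators:
$$C_\Lambda^T\prod_{k\ne0}\big(1-e^{-T\omega_k}\big)^{-1}.$$
Here $C_\Lambda$ does not depend on $T$, and $a_0\omega_k^2$ is the symbol of $\nabla^*a\nabla$ at the spatial momentum $k$.

All the other prefactors are also exponential in $T$. Taking absolute values, we find a real number $\mathsf E_\ell$, independent of $\beta$, such that
$$\operatorname{Tr}e^{-\beta\ell(\delta H-\mathsf E_\ell)}=\big(1+O_{L,\beta}(\ell^{-\sigma})\big)\prod_{k\ne0}\big(1-e^{-\beta\ell\omega_k}\big)^{-1}.\tag{5.4}$$

Put $\mathbf c=a/(a_0\delta^2)=2g\,a/(ra_0)$. Since $\omega_k\ge c|k|$, the right side of (5.4) converges to $\sum_ie^{-\beta\delta\epsilon_i}$ for every $\beta\in\mathbb N$.

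Let $x_i=e^{-\ell(\delta E_i-\mathsf E_\ell)}$. The measures $\sum_ix_i\delta_{x_i}$ have convergent moments. Their supports are uniformly bounded, by the case $\beta=1$. They therefore converge weakly, so the counting measures of the $x_i$ converge vaguely on $(0,\infty)$. This means that $x_i\to e^{-\delta\epsilon_i}$ for each $i$, which is (1.6).

Finally $|\mathbf a-\mathbf a_*|\le C\kappa$, and $\kappa$ can be taken arbitrarily small as $\varepsilon\to0$. This gives the limit of $\mathbf c/(2g)$. $\square$

### 5.3. Convergence of density matrices

**Lemma 5.3 (Off-diagonal long-range order).** *There is $\sigma>0$ such that, for $T=\beta\ell$ and all $x,y\in\Lambda$,*
$$\frac{\operatorname{Tr}\big(a_x^\dagger a_ye^{-T\delta H}\big)}{\operatorname{Tr}e^{-T\delta H}}=\rho\,\bar u_xu_y\Big(1+O_L(s^{2\sigma})+O_{L,\beta}(\ell^{-\sigma})\Big).$$

*Proof.* **Representation.** We have
$$a_x^\dagger a_ye_n=\rho\bar u_xu_y\,\frac{n_y}{\rho_y}\,e_{n+\delta_x-\delta_y}.$$
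The numerator is thus $\rho\bar u_xu_y$ times a sum over currents with a source and a sink at the points $(0,x)$ and $(0,y)$. There is an extra factor $1+\nu^{\rm in}/(s\rho_y)$ in one cell.

We repeat the proof of Proposition 4.2 and expand this factor as well. Since $1/(s\rho_y)\le s\le\kappa^2$, we obtain an activity $K_0^\bullet$ with $\|K_0^\bullet-K_0\|_0\le C_Ls$. The mean $\bar I$ now ranges over a translate of the grid (4.5). The Gaussian current is centered at $\bar J+J^\bullet$, where
$$J^\bullet=s\,\mathbf a\,\xi\,\Delta^{-1}\big(\delta_{(0,x)}-\delta_{(0,y)}\big).$$
This current is $\mathbf a^{-1}$-orthogonal to the divergence-free ones. Hence the normalization in (4.6) changes only by the factor
$$e^{-\frac12\langle J^\bullet,\mathbf a^{-1}J^\bullet\rangle}=e^{-O(s^2)},$$
where we used $D\ge3$.

Put $J^\bullet_{j+1}=(m_j-m_{j+1})J^\bullet$. It is supported within $\ell_{j+1}/4$ of the two points. Only modes with nonzero spatial momentum contribute to $J^\bullet$, so (3.1) gives
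$$\|J^\bullet_{j+1}\|_{j,2D}+\|m_jJ^\bullet\|_{j,2D}\le Cs\,\ell_j^{1-D/2},\qquad j\ge1.\tag{5.5}$$
Also $\sup|J_1^\bullet|\le C_Ls$, because $(1-m_1)/\Delta=a_0^{-1}(1+\omega^2)^{-1}+O_L((1+\omega^2)^{-2})$.

**The perturbed flow.** Define $K^\bullet_{j+1}$ from $K_j^\bullet$ by (3.8), with $J'=J^\bullet_{j+1}$ and
$$\mathsf e^\bullet_{j+1}(B,J)=\sum_{X\text{ small},\ \pi(X)=B}\mathbb E'K_j^\bullet(X,0)+\mathsf e_{j+1}(B,J)-\mathsf e_{j+1}(B,0).$$
Identity (3.9) remains true. By induction, $K_j^\bullet(X)=K_j(X)$ whenever $X^+$ lies in a box at distance at least $\ell_j$ from the two points. So $K_j^\bullet$ and $K_j$ differ on at most $C$ small polymers, and $\mathsf e_j^\bullet$ and $\mathsf e_j$ differ on at most $C$ blocks.

For the exceptional small polymers and $j\ge1$, subtracting the value at $J=0$ gains a factor $CL^{-D/2}$. This follows from the first order version of the Taylor estimate for (3.12). The other small polymers and the derivative terms contribute at most $C_L\|K_j\|_j$. Large polymers and nonlinear terms are estimated as in Proposition 3.3. Therefore $\|K_1^\bullet\|_1\le C_L\kappa$ and
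$$\|K^\bullet_{j+1}\|_{j+1}\le\tfrac14\|K_j^\bullet\|_j+C_L\big(\|K_j\|_j+\|K_j^\bullet\|_j^2\big),\qquad j\ge1.$$
Consequently $\|K_j^\bullet\|_j$, $|\mathsf e_j^\bullet(B,0)|$ and $|\mathsf e_j(B,0)|$ are all at most $C_L\kappa2^{-j}$.

**Comparison of the two flows.** Let $\mathsf d_j$ be the norm of $K_j^\bullet-K_j$, defined with the absolute value in place of $|\cdot|_{j,J}$. If $w$ dominates $|K_j(X)|_{j,J}$, convexity gives
$$|K_j(X,J+J')-K_j(X,J)|\le\|J'\|_{j,D}\big(w(J)+w(J+J')\big).$$
Telescope the products in (3.8) and apply Lemma 3.2. This yields
$$\mathsf d_{j+1}+|\mathsf e^\bullet_{j+1}(B,0)-\mathsf e_{j+1}(B,0)|\le C_L(\mathsf d_j+s).$$
Combining this with the previous bound, we get
$$\sum_{j\ge1}\sum_B|\mathsf e_j^\bullet(B,0)-\mathsf e_j(B,0)|\le C_L\sum_{j\ge1}\min\big(C_L^js,\,2^{-j}\big)\le C_Ls^{2\sigma}$$
for some $\sigma>0$.

At the last scale, (5.3) holds for $K_j^\bullet$ as well, by (5.5) and the remark on translated grids. The prefactors common to the numerator and the denominator cancel, and the lemma follows. $\square$

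*Proof of Theorem 1.1.* The product in (5.4) is $1+O(e^{-c\beta})$, uniformly in $\ell$ and in the parameters. We can therefore fix $\beta$ such that, with $T=\beta\ell$ and $\ell$ large,
$$\frac{\operatorname{Tr}e^{-2T\delta H}}{\big(\operatorname{Tr}e^{-T\delta H}\big)^2}>\frac12.$$
The left side is at most the largest eigenvalue of the Gibbs state. Hence the ground state $\Psi$ is unique, and its weight in the Gibbs state exceeds $1/2$.

The operator $1-a^\dagger(u_\Lambda)a(u_\Lambda)/N$ is non-negative. By Lemma 5.3, its Gibbs expectation is at most $C_L(s^{2\sigma}+\ell^{-\sigma})$. Its expectation in $\Psi$ is at most twice as large. Since $s^2\le\sqrt g/\rho$, this proves (1.4). Decreasing $\varepsilon$ makes the first term there less than $1/2$.

Finally, (1.5) follows from
$$\operatorname{Tr}\Big|\gamma_\Psi^{(k)}-|u_\Lambda^{\otimes k}\rangle\langle u_\Lambda^{\otimes k}|\Big|\le2\sqrt{k\big(1-\langle u_\Lambda,\gamma_\Psi^{(1)}u_\Lambda\rangle\big)}.\qquad\square$$
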